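# MEAN-FIELD CRITICAL BEHAVIOR IN RANDOM LATTICE FERROMAGNETS

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider Ising ferromagnets on $\mathbb Z^d$ with quenched i.i.d. couplings of any bounded distribution, dilution included. The disorder can destroy the Gibbs property of the averaged system. We ask: Does it also change the critical behavior? We treat the nearest neighbor model in high dimensions and sufficiently spread-out models in every dimension $d>6$. For these we prove that the susceptibility diverges with the mean-field exponent $\gamma=1$, while the specific heat stays bounded. At the point of divergence the Gibbs measure is almost surely unique, and block spins obey a quenched central limit theorem with non-random normalization. The required dimension and range do not depend on the distribution of the couplings.

## I. Introduction

This paper describes how a ferromagnet with quenched random couplings approaches its critical point in high dimensions. The disorder need not be weak.

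Why is this harder than the pure case? Averaging over the couplings $J$ restores translation invariance, but the averaged weights contain the factor $1/Z(J)$, which depends on all couplings at once. Külske [K], following [EMSS], showed that this factor can make the **joint measure** of spins and couplings non-Gibbsian. The rare, strongly coupled regions behind this effect also produce Griffiths singularities [Gri]. So one cannot simply study the critical point by treating the joint measure as a Gibbs measure, see [EKM]. Nevertheless, the Harris criterion [H] predicts that weak disorder leaves the mean-field exponents unchanged for $d>4$.

For the pure model, mean-field behavior was proved by Aizenman [A] and Fröhlich [F] using reflection positivity, and by Sakai [S] using a lace expansion. Both methods rely on translation invariant couplings. For random couplings there are bounds on the critical temperature [ACCN] and a lower bound on a correlation length exponent [CCFS]. Recent work [O] treats critical interfaces of the planar model at weak disorder. To our knowledge, no critical exponent has been determined for a short range ferromagnet with i.i.d. disorder in any dimension $d>2$.

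Our starting point is that the non-local factor $1/Z(J)$ is **monotone**. This allows us to average the backbone expansion of [A], [AF] one path at a time. The averaged two-point function then turns out to satisfy the same type of differential inequalities that Aizenman and Newman [AN] found for percolation. From these we deduce the triangle condition, which for percolation is due to Hara and Slade [HS]. The idea of replacing the lace expansion by a bootstrap between an upper and a nearly matching lower inequality comes from Duminil-Copin and Panis [DP], see also [DMPS]. We give a short Fourier version of it.

### Basic Definitions:

The **bonds** are the pairs $e=\{x,y\}$ with $x-y\in\mathcal N$. We consider two choices of $\mathcal N$.

**(i) The nearest neighbor model:** $\mathcal N=\{x\in\mathbb Z^d:|x|_1=1\}$.

**(ii) The spread-out model:** $\mathcal N=\{x\in\mathbb Z^d:0<|x|_\infty\le R\}$.

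Put $n=|\mathcal N|$, $D=1_{\mathcal N}/n$ and $\ell^2=\sum_x|x|^2D(x)$. The **couplings** $J_e$ are i.i.d., with a law $\nu\ne\delta_0$ of bounded support in $[0,\infty)$. We write $\mathbb P,\mathbb E$ for their distribution and expectation. The Hamiltonian is
$$H^J(\sigma)=-\sum_{e=\{x,y\}}J_e\sigma_x\sigma_y,\qquad \sigma_x=\pm1. \tag{1.1}$$
Let $\langle\cdot\rangle$ be the infinite volume state with free boundary conditions, at inverse temperature $\beta$ and fixed $J$. The **averaged two-point function**, the **susceptibility** and the **correlation length** are given by
$$G(x)=\mathbb E\langle\sigma_0\sigma_x\rangle,\qquad \chi=\sum_xG(x),\qquad \xi^2=\frac1\chi\sum_x|x|^2G(x). \tag{1.2}$$

**Definition:** *The **critical point** is $\beta_c=\sup\{\beta:\chi<\infty\}$.*

We measure temperature by
$$p=p(\beta)=n\,\mathbb E\tanh(\beta J_e),\qquad p_c=p(\beta_c). \tag{1.3}$$
This function has a continuous, strictly positive derivative. So $p_c-p$ is comparable to $\beta_c-\beta$ when $\beta_c<\infty$. Our question is:

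**How do these quantities behave as $\beta\uparrow\beta_c$, and what does the state at $\beta_c$ look like?**

**Theorem 1:** *Fix $0<\kappa\le10^{-3}$. There are constants $d_0(\kappa)$ and $R_0(d,\kappa)$, independent of $\nu$, with the following property. Consider the nearest neighbor model with $d\ge d_0$, or the spread-out model with $d\ge7$ and $R\ge R_0$. Assume $\beta_c<\infty$. Then:*

*(i) For all $\beta<\beta_c$,*
$$\frac1{p_c-p}\le\chi\le\frac{1+\kappa}{p_c-p}. \tag{1.4}$$
*In particular $\chi\asymp(\beta_c-\beta)^{-1}$ and $1\le p_c\le1+\kappa$.*

*(ii) For all $\beta<\beta_c$ we have $\chi^{1-\kappa}\le1+\xi^2/\ell^2\le\chi^{1+\kappa}$.*

*(iii) The specific heat is bounded: the mean bond energy $\mathbb E[J_{xy}\langle\sigma_x\sigma_y\rangle]$ is a Lipschitz function of $\beta\in[0,\beta_c]$.*

*(iv) For every $\beta\le\beta_c$, including $\beta=\beta_c$, there is $\mathbb P$-a.s. a unique Gibbs measure.*

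The assumption $\beta_c<\infty$ holds as soon as $n\,\nu(J>0)>1+\kappa$, see III.2.

Our second result, Theorem 2 in III.3, concerns the state at $\beta_c$. Block spins of linear size $L$ have an anomalously large variance there, at least of order $L^{d+1.95}$. Their law at fixed $J$ is nevertheless asymptotically Gaussian, with a variance that does not depend on $J$.

For the question of [K] we obtain:

**Corollary:** *Suppose in addition that $\nu$ has finite support. For $\beta\le\beta_c$ the finite volume joint measures converge to a limit that is independent of the boundary condition and almost Gibbs.*

Indeed, convergence follows from (iv). Uniqueness is unaffected by changing finitely many couplings. So Proposition 2 of [K], with the remark after it, shows that $(J,\sigma)$ is a good configuration whenever $J$ has a unique Gibbs measure.

Our results cover $\beta\le\beta_c$ only. We do not prove that the spontaneous magnetization is positive for every $\beta>\beta_c$, as it is in the pure model [ABF]. Dimensions $5$ and $6$ are not covered, and (ii) determines the correlation length exponent only up to an error $\kappa/2$.

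Chapter II derives the differential inequalities, which hold in every dimension. Chapter III deduces the triangle condition and then Theorems 1 and 2.

## II. Inequalities for the averaged correlations

We first recall the backbone expansion and prove three estimates at fixed couplings (Lemma 1). We then average them (Lemma 2) and obtain the differential inequalities (Proposition 1).

**Notation:** Consider a finite graph, with parallel bonds allowed, and numbers $t_e\in[0,1]$. Later we take $t_e=\tanh(\beta J_e)$. Let $\langle\cdot\rangle_t$ be the state with weights $\prod_e(1+t_e\sigma_e)$, where $\sigma_X=\prod_{x\in X}\sigma_x$. For a set $F$ of bonds, let $\partial F$ be its set of sites of odd degree and $t^F=\prod_{e\in F}t_e$. Then
$$\langle\sigma_X\rangle_t=\frac1{Z(t)}\sum_{\partial F=X}t^F,\qquad Z(t)=\sum_{\partial F=\emptyset}t^F. \tag{2.1}$$
Put $\tau_t(x,y)=\langle\sigma_x\sigma_y\rangle_t$. We write $t\setminus B$ for $t$ with the values on the bond set $B$ replaced by zero.

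To **wire** a set $A$ of sites means to join its sites by extra bonds of value $1$. The result is denoted by $t^A$, and $t$ is regarded as zero on the extra bonds. Let $m_t(A,A')$ be the correlation between the common spin of $A$ and that of $A'$, when each of the two sets is wired. It does not depend on the bonds inside $A$ or inside $A'$.

We use two classical facts.

(i) *Griffiths' inequalities.* All $\langle\sigma_X\rangle_t$ are increasing in $t$. Moreover, if $t'\ge t$ and the two agree off $B$, then $Z(t')/Z(t)$ is increasing in the couplings off $B$. Indeed, this ratio is the $\langle\cdot\rangle_t$-expectation of a polynomial in the spins with non-negative coefficients.

(ii) *Harris' inequality* [Ha]. Let the $t_e$ be independent. Let $X\ge0$ be decreasing in the couplings off $B$, and let $Y\ge0$ not depend on the couplings on $B$. Conditioning on the couplings on $B$ gives
$$\mathbb EXY\le\mathbb EX\,\mathbb EY\ \text{ for increasing }Y,\qquad \mathbb EXY\ge\mathbb EX\,\mathbb EY\ \text{ for decreasing }Y. \tag{2.2}$$

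Fix an order on the bonds, with extra bonds last. Given $F$ and a starting site $x$, define a walk as follows. At the current site, inspect the incident bonds not inspected before, in order, until one is found that lies in $F$. Cross it and repeat.

A **backbone** $\gamma$ is an initial piece of such a walk, possibly of length zero. We also write $\gamma$ for its set of bonds, and $V(\gamma)$ for its set of sites. The backbone determines the set $\bar\gamma$ of bonds inspected so far, all of which meet $V(\gamma)$. A set $F$ produces $\gamma$ if and only if $F\cap\bar\gamma=\gamma$. Put
$$\rho_t(\gamma)=t^\gamma\,\frac{Z(t\setminus\bar\gamma)}{Z(t)}. \tag{2.3}$$

We write $\gamma:x\to T$ if $\gamma$ starts at $x$ and ends at its first visit to $T$. If $x\notin T$ and $\partial F=\{x\}\cup X$ with $X\subset T$, then by parity the walk cannot get stuck before it reaches $T$. Sorting (2.1) by the backbone therefore gives, for $X\subset T$,
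$$\langle\sigma_x\sigma_X\rangle_t=\sum_{\gamma:x\to T}\rho_t(\gamma)\,\langle\sigma_{\mathrm{end}(\gamma)}\sigma_X\rangle_{t\setminus\bar\gamma}. \tag{2.4}$$
For $x\in T$ this is trivial. In particular $\tau_t(x,y)=\sum_{\gamma:x\to y}\rho_t(\gamma)$.

For four sites, not necessarily distinct, take $T=\{x_2,x_3,x_4\}$. With $\{i,j,k\}=\{2,3,4\}$ we get
$$\sum_{i=2}^4\sum_{\substack{\gamma:x_1\to x_i\\ x_j,x_k\notin V(\gamma)}}\rho_t(\gamma)\tau_{t\setminus\bar\gamma}(x_j,x_k)\ \le\ \langle\sigma_{x_1}\cdots\sigma_{x_4}\rangle_t\ \le\ \sum_{i=2}^4\sum_{\gamma:x_1\to x_i}\rho_t(\gamma)\tau_{t\setminus\bar\gamma}(x_j,x_k). \tag{2.5}$$

Part (a) of the next lemma is standard [AF], and part (b) is an inequality of Simon's type [Si].

**Lemma 1:** *(a) $\rho_t(\gamma)$ is decreasing in $t_e$ for every $e\notin\gamma$.*

*(b) For $a\in A$ and $a'\in A'$,*
$$\tau_t(a,a')\le m_t(A,A')\le\sum_{w\in A,\,w'\in A'}\tau_t(w,w').$$

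*(c) If $A'$ is disjoint from $A=V(\gamma)$, then $\rho_{t^{A'}}(\gamma)\ge\big(1-m_t(A,A')\big)\rho_t(\gamma)$.*

**Proof:** (a) For $e\in\bar\gamma\setminus\gamma$, only the denominator in (2.3) depends on $t_e$. For $e\notin\bar\gamma$ use fact (i).

(b) The lower bound is fact (i). A backbone $b\to A$ uses no bond inside $A$. So for any couplings $s$ and any site $b$, (2.4) and (a) give
$$\tau_{s^A}(b,a)\le\sum_{\gamma:b\to A}\rho_{s^A}(\gamma)\le\sum_{\gamma:b\to A}\rho_s(\gamma)\le\sum_{w\in A}\tau_s(b,w).$$
Apply this once to $A$ and once to $A'$.

(c) Put $t'=t^{A'}$. Expanding $1+t_e\sigma_e=(1-t_e)+2t_e1_{\sigma_e=1}$ gives the random-cluster measure $\phi_t$, see [G]. Let $C$ be the set of sites connected to $A$, and $\bar C$ the set of bonds meeting $C$. For $s\in\{t,t'\}$ we have
$$Z(s)\,\phi_s(A\not\leftrightarrow A')=\sum_{C\supset A,\ C\cap A'=\emptyset}z(C)\,Z(s\setminus\bar C).$$
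Here $z(C)\ge0$ depends only on the couplings on $\bar C$, so it is the same for $t$ and $t'$. Since $\bar C\supset\bar\gamma$, fact (i) gives
$$\frac{Z(t'\setminus\bar C)}{Z(t\setminus\bar C)}\le\frac{Z(t'\setminus\bar\gamma)}{Z(t\setminus\bar\gamma)}.$$
Summing over $C$ we obtain
$$Z(t')\,\phi_{t'}(A\not\leftrightarrow A')\le Z(t)\,\frac{Z(t'\setminus\bar\gamma)}{Z(t\setminus\bar\gamma)}.$$
This says that $\rho_{t'}(\gamma)\ge\phi_{t'}(A\not\leftrightarrow A')\,\rho_t(\gamma)$. Wiring $A$ as well increases the connection probability, so $\phi_{t'}(A\leftrightarrow A')\le m_t(A,A')$. $\diamondsuit$

Now let the $t_e$ be independent, not necessarily with the same law. Put $W(\gamma)=\mathbb E\rho_t(\gamma)$ and $G(x,y)=\mathbb E\tau_t(x,y)$. The loss in the lower bound (2.5) is measured by
$$\Theta(x,y;u,v)=\sum_{\gamma:x\to y}\rho_t(\gamma)\Big[\tau_t(u,v)-1_{u,v\notin V(\gamma)}\,\tau_{t\setminus\bar\gamma}(u,v)\Big]\ \ge0. \tag{2.6}$$

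**Lemma 2:** *(a) For all sites $w,w'$,*
$$\sum_{\gamma:x\to y,\ w\in V(\gamma)}W(\gamma)\le G(x,w)G(w,y),$$
$$\sum_{\gamma:x\to y,\ w,w'\in V(\gamma)}W(\gamma)\le G(w,w')\big[G(x,w)G(w',y)+G(x,w')G(w,y)\big].$$

*(b) For all sites $x,y,u,v$,*
$$\mathbb E\,\Theta(x,y;u,v)\le\sum_{w,w'}G(x,w)G(w,w')G(w',y)\big[G(u,w)G(v,w')+G(v,w)G(u,w')\big].$$

*(c) Let $\gamma,\gamma'$ have no common site, and put $m=m_t(V(\gamma),V(\gamma'))$. Then*
$$\mathbb E\big[\rho_t(\gamma)\,\rho_{t\setminus\bar\gamma}(\gamma')\,(1-m)^2\big]\ge W(\gamma)W(\gamma')(1-\mathbb Em)^3.$$

**Proof:** (a) Cut $\gamma$ at its first visit to $w$. The backbones with a given first piece $\gamma_1$ have total weight $\rho_t(\gamma_1)\tau_{t\setminus\bar\gamma_1}(w,y)$. By Lemma 1(a) and (2.2) with $B=\gamma_1$,
$$\mathbb E\big[\rho_t(\gamma_1)\,\tau_{t\setminus\bar\gamma_1}(w,y)\big]\le W(\gamma_1)\,G(w,y). \tag{2.7}$$
This holds for any backbone $\gamma_1$ and any two sites $w,y$. Summing over $\gamma_1:x\to w$ gives the first bound. For the second, cut at the later of the first visits to $w$ and $w'$. Then use (2.7) and the first bound.

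(b) Fix $\gamma$ and put $A=V(\gamma)$. Expand $\tau_t(u,v)$ by (2.4), starting at $u$, with $T=A\cup\{v\}$.

Backbones that avoid $A$ occur only if $u,v\notin A$, and they use no bond of $\bar\gamma$. By Lemma 1(a) they contribute at most the subtracted term in (2.6). A backbone $\delta$ that ends in $A$ uses no bond of $\gamma$. Hence, by Lemma 1(a),(b), the bracket in (2.6) is at most
$$\sum_{\delta:u\to A}\rho_{t\setminus\gamma}(\delta)\;m_{t\setminus\bar\delta}(A,\{v\}).$$
Multiply by $\rho_t(\gamma)$ and average. The factor $m$ is increasing and does not depend on the bonds in $\gamma\cup\delta$. Both factors $\rho$ are decreasing off $\gamma\cup\delta$. By (2.2) and Lemma 1(b), we may therefore replace $m$ by $\sum_{w'\in A}G(v,w')$.

The remaining sum over $\delta$ is at most $\sum_{w\in A}\tau_{t\setminus\gamma}(u,w)$. A second use of (2.2) gives
$$\mathbb E\,\Theta\le\sum_{\gamma:x\to y}W(\gamma)\sum_{w,w'\in V(\gamma)}G(u,w)G(v,w').$$
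Now apply (a).

(c) Write $f=\rho_t(\gamma)$ and $g=\rho_{t\setminus\bar\gamma}(\gamma')$. By (2.2) with $B=\gamma\cup\gamma'$ and Jensen's inequality, the left side is at least $\mathbb E[fg]\,(1-\mathbb Em)^2$.

Let $\tilde f$ be the weight of $\gamma$ after wiring $V(\gamma')$. Lemma 1 gives $f\ge\tilde f\ge(1-m)f$. Both $\tilde f$ and $g$ are decreasing off $\gamma\cup\gamma'$. Moreover, $\tilde f$ does not depend on the couplings on $\gamma'$, and $g$ does not depend on those on $\gamma$.

Condition on the couplings on $\gamma\cup\gamma'$ and apply Harris' inequality. The two conditional means are independent, so
$$\mathbb E[fg]\ge\mathbb E[\tilde fg]\ge\mathbb E\tilde f\;\mathbb Eg.$$
Finally $\mathbb E\tilde f\ge W(\gamma)(1-\mathbb Em)$ by (2.2), and $\mathbb Eg\ge W(\gamma')$ by Lemma 1(a). $\diamondsuit$

**Remark:** The weight of $\gamma$ falls when the couplings on $\gamma'$ rise, which has the wrong sign for a lower bound. Wiring $\gamma'$ removes this dependence, and Lemma 1(c) bounds the price. Nowhere do we need the mean of a product of two quenched correlation functions. This is why the strength of the disorder plays no role.

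We return to $\mathbb Z^d$. Convolution is written $*$, and a prime on a function denotes $d/dp$. Put
$$H(z)=G(z)\,(G*D*G)(z).$$

**Proposition 1:** *For $\beta<\beta_c$ each $G(x)$ is locally Lipschitz in $p$. For almost every $p$, pointwise on $\mathbb Z^d$,*
$$G*D*G-4\,G*H*G\ \le\ G'\ \le\ G*D*G. \tag{2.8}$$
*If $\beta_c<\infty$, then $\chi\ge(p_c-p)^{-1}$.*

**Proof:** We work first in a finite volume $\Lambda$ with free boundary conditions. For $e=\{u,v\}$ put $s=t\setminus\{e\}$ and
$$C_e=\langle\sigma_x\sigma_y\sigma_u\sigma_v\rangle_s-\tau_s(x,y)\tau_s(u,v)\ge0.$$
Then $\partial\tau_t(x,y)/\partial t_e=C_e\,(1+t_e\tau_s(u,v))^{-2}$. Since $s$ is independent of $J_e$, (1.3) gives
$$\frac1n\sum_e\mathbb E\big[C_e(1-\tau_s(u,v))^2\big]\le G'(x,y)\le\frac1n\sum_e\mathbb EC_e. \tag{2.9}$$

*Upper bound.* On the right side of (2.5), the backbones $x\to y$ contribute at most $\tau_s(x,y)\tau_s(u,v)$. Applying (2.7) to the other two sums gives
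$$\mathbb EC_e\le G(x,u)G(v,y)+G(x,v)G(u,y).$$
Here and below we use that deleting $e$ decreases $G$. Summing over $e$ gives the upper bound in (2.8).

*Lower bound.* The left side of (2.5) gives
$$C_e\ge M(u,v)+M(v,u)-\Theta(x,y;u,v),\qquad M(u,v)=\sum\rho_s(\gamma)\,\rho_{s\setminus\bar\gamma}(\gamma').$$
The sum runs over pairs $\gamma:x\to u$, $\gamma':y\to v$ without a common site, and $\Theta$ is evaluated at $s$.

For such a pair, $\tau_s(u,v)\le m_s(V(\gamma),V(\gamma'))$. Neither backbone uses $e$, so deleting $e$ increases their weights. By Lemma 2(c) and Lemma 1(b), the pair contributes to $\mathbb E[M(u,v)(1-\tau_s(u,v))^2]$ at least
$$W(\gamma)W(\gamma')\Big(1-3\sum_{w\in V(\gamma),\,w'\in V(\gamma')}G(w,w')\Big).$$
This expression is non-positive for pairs with a common site, so we may sum it over all pairs. By Lemma 2(a) the sum is at least
$$G(x,u)G(v,y)-3\sum_{w,w'}G(x,w)G(w,u)\,G(w,w')\,G(v,w')G(w',y).$$
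Multiplying by $D(u-v)$ and summing over $u,v$ gives $G*D*G-3\,G*H*G$, in its finite volume form. By Lemma 2(b), $n^{-1}\sum_e\mathbb E\Theta\le G*H*G$. This proves the lower bound.

Now integrate both bounds in $p$ and let $\Lambda\uparrow\mathbb Z^d$. The functions $G$ increase to their limits, and all sums are finite when $\chi<\infty$. This gives (2.8).

For the last claim put $\chi_\Lambda=\max_x\sum_yG_\Lambda(x,y)$. The finite volume upper bound gives $\chi_\Lambda'\le\chi_\Lambda^2$ almost everywhere. Hence $1/\chi_\Lambda(\tilde p)\ge1/\chi(p)-(\tilde p-p)$ for $\tilde p>p$. So $\chi(\tilde p)<\infty$ whenever $\tilde p-p<1/\chi(p)$. $\diamondsuit$

## III. The critical behavior

### III.1: The triangle condition

Integrals over $k\in[-\pi,\pi]^d$ and volumes $|\cdot|$ refer to normalized Lebesgue measure. Put $\lambda(k)=1-\hat D(k)$ and $\alpha=\min(d,11)/2\ge7/2$. The dimension enters through the estimate
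$$|\{k:\lambda(k)\le u\}|\le C_0\,u^\alpha\qquad(u>0). \tag{3.1}$$
In the spread-out model $\lambda(k)\ge c_d|k|^2$ uniformly in $R$, so (3.1) holds with $C_0=C_0(d)$.

In the nearest neighbor model with $d\ge12$, $\lambda$ is the average of its $12$-dimensional versions over all choices of $12$ coordinates. By convexity, $\int\lambda^{-11/2}$ is at most its finite value for $d=12$. So there $C_0$ is an absolute constant.

Since $G$ is a covariance, $0\le\hat G\le\chi$. For $\beta<\beta_c$ define
$$A_j=\int\hat G^j=G^{*j}(0),\qquad T_j=\|D*G^{*j}\|_\infty,\qquad s=\int_0^p\chi\,dp.$$
In this section, constants $C$ depend only on $\kappa$ and $C_0$.

**Proposition 2:** *Put $\epsilon=\kappa^2/300$. If $n\ge n_0(\kappa,C_0)$, then for all $\beta<\beta_c$ we have $T_3\le\epsilon$ and*
$$(1-4\epsilon)\chi^2\le\chi'\le\chi^2\ \text{ a.e.},\qquad e^{(1-4\epsilon)s}\le\chi\le e^s, \tag{3.2}$$
$$\frac{\chi-\hat G(k)}{\hat G(k)}+\lambda(k)\ge\lambda(k)\,e^{(1-\kappa)s}\qquad\text{if }\hat G(k)>\kappa\chi, \tag{3.3}$$
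$$A_j\le C\,e^{((j-\alpha)_++8\kappa)s}\qquad(j\ge4). \tag{3.4}$$

**Proof:** The function
$$E(p)=\frac1n+3\int_0^pT_4\,dp$$
is continuous and increasing. We assume $E\le\epsilon$ on an interval $[0,p_1]$. On this interval we prove all the claims, and also that $E\le\epsilon/2$. Since $E(0)=1/n$, continuity then extends the result to all $\beta<\beta_c$.

*Step 1: The error term.* By (2.8), $(D*G^{*3})'\le3T_4$ pointwise. So $T_3\le E\le\epsilon$, and in particular $\hat H(0)=D*G^{*3}(0)\le\epsilon$. Summing (2.8) over $\mathbb Z^d$ gives (3.2).

Fix $k$ and put
$$N=\chi-\hat G(k),\qquad b=N/\chi,\qquad a=1-b,\qquad U=\hat H(0)-\hat H(k).$$
Thus $U=\sum_z(1-\cos kz)\,G(z)\,(G*D*G)(z)$. We differentiate, using the upper bound in (2.8).

The last two factors $G$ contribute at most $2NT_3$. For the first factor we use $1-\cos(\theta_1+\theta_2+\theta_3)\le3\sum_i(1-\cos\theta_i)$, which gives at most $6NT_3+3\lambda T_4$. Since $U=0$ at $p=0$ and $N\,dp=b\,ds$, we obtain
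$$U\le8\epsilon I+\epsilon\lambda,\qquad\text{where } I=\int_0^sb\,ds. \tag{3.5}$$
We also have the trivial bound $U\le2\epsilon$.

Now multiply the lower bound in (2.8) by $1-\cos kx\ge0$ and sum over $x$. This yields
$$N'\ge(1-4\hat H(0))(\chi^2-\hat G^2)+\hat G^2(\lambda-4U).$$
Together with $\chi'\le\chi^2$ it gives
$$\frac{db}{ds}\ge b\,(a-8\epsilon)+a^2(\lambda-4U). \tag{3.6}$$

As long as $b\le1/2$, (3.5) and (3.6) give $db/ds\ge b/4-32\epsilon I$. Hence $\frac d{ds}(b-I/8)\ge\frac18(b-I/8)$. Both $b$ and $I$ start at zero, so $I\le8b$ up to the first time that $b=1/2$.

For $1/4\le b\le1/2$, the trivial bound on $U$ gives $db/ds\ge b/4-8\epsilon>0$. So after that time $b\ge1/2$, and then $U\le2\epsilon\le4\epsilon b$. At all times we therefore have
$$U\le64\epsilon b+\epsilon\lambda.$$

*Step 2: Large values of $\hat G$ occur only at small $\lambda$.* Insert the last bound in (3.6). Since $264\epsilon\le\kappa^2$, we get for $a\ge\kappa$
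$$\frac{db}{ds}\ge b\,(a-264\epsilon)+(1-4\epsilon)a^2\lambda\ge(1-\kappa)(ab+a^2\lambda).$$
In particular, $a$ is non-increasing where $a\ge\kappa$. So if $a>\kappa$ at some time, then $a>\kappa$ at all earlier times. During these times $y=b/a$ satisfies
$$\frac{dy}{ds}\ge(1-\kappa)(y+\lambda),\qquad y(0)=0.$$
Integration gives (3.3). As $y\le1/\kappa$ and $\lambda\le2$, it follows from (3.1) that
$$|\{k:\hat G(k)>\kappa\chi\}|\le C\,e^{-\alpha(1-\kappa)s}. \tag{3.7}$$

*Step 3: The moments of $\hat G$.* By (2.8),
$$A_j'=j\,G'*G^{*(j-1)}(0)\le j\,D*G^{*(j+1)}(0)\le jA_{j+1}. \tag{3.8}$$
Split the integral $A_7$ according to whether $\hat G\le\kappa\chi$. With (3.7) and (3.2) we find
$$\frac{dA_6}{ds}\le6\kappa A_6+C\,e^{(6-\alpha+6\kappa)s}.$$
Since $6-\alpha\ge1/2$, this gives $A_6\le Ce^{(6-\alpha+6\kappa)s}$.

For $j>6$ use $A_j\le\chi^{j-6}A_6$. For $j=5$ and then $j=4$, integrate $dA_j/ds\le je^{-(1-\kappa)s}A_{j+1}$, which follows from (3.8) and (3.2). This proves (3.4).

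*Step 4: Closing the argument.* We have both $T_4\le\chi^4/n$ and $T_4\le A_4$. Since $\alpha\ge7/2$, (3.2) and (3.4) give
$$E\le\frac1n+3\int_0^\infty\min\big(n^{-1}e^{3s},\ Ce^{-s/4}\big)\,ds.$$
The right side tends to zero as $n\to\infty$. So it is at most $\epsilon/2$ for $n\ge n_0(\kappa,C_0)$. $\diamondsuit$

From now on $d_0$ and $R_0$ are chosen so that $n\ge n_0$.

**Proposition 3:** *Put $r=\alpha-\frac1{10}>3$. Then $\sup_{\beta<\beta_c}\int\hat G^r<\infty$. In particular, if $\beta_c<\infty$, the triangle diagram $G^{*3}(0)$ is finite at $\beta_c$, and $G(x)\to0$ there as $|x|\to\infty$.*

**Proof:** Write $G=\delta_0+\sum_{i\ge0}g_i$, where $g_i$ is the increment of $G$ over the part of $[0,s]$ that lies in $[i,i+1]$. By (2.8) and (3.2),
$$0\le g_i\le e^{-(1-\kappa)i}\,G*D*G,$$
with $G$ evaluated at the right end of that part. For $j\in\{2,4,6\}$ with $2j\ge\alpha$, (3.4) gives
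$$\int|\hat g_i|^j=g_i^{*j}(0)\le e^{-j(1-\kappa)i}A_{2j}\le C\,e^{(j-\alpha+14\kappa)i}.$$
Interpolate by Hölder's inequality, between $j=2$ and $j=4$ if $\alpha\le4$, and between $j=4$ and $j=6$ if $\alpha\ge9/2$. The same bound then holds with $r$ in place of $j$. Its exponent is negative, so $\sum_i\|\hat g_i\|_r\le C$.

Finally, $G(x)$ is an increasing limit of continuous increasing functions of $\beta$, hence left-continuous. So the bounds on $G^{*3}(0)$ and $\sum_xG(x)^2$ extend to $\beta_c$. $\diamondsuit$

### III.2: Exponents and uniqueness at the critical point

**Proof of Theorem 1:** (i) The lower bound is part of Proposition 1. For the upper bound, integrate $-(1/\chi)'\ge1-4\epsilon$ from $p$ to $p_c$.

Proposition 2 did not assume $\beta_c<\infty$. The same inequality therefore shows that $p\le1+\kappa$ whenever $\beta<\beta_c$. This proves the criterion for $\beta_c<\infty$ stated after the theorem.

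(ii) By (2.8), $N'\le\chi^2-\hat D\hat G^2\le2\chi N+\lambda\chi^2$. Hence $N\le\lambda(e^{2s}-e^s)$. Let $k\to0$ along a coordinate axis. By lattice symmetry, $N/\lambda\to\chi\xi^2/\ell^2$. Together with (3.3) and $\chi\le e^s$ this gives
$$e^{(1-\kappa)s}\le1+\xi^2/\ell^2\le e^{2s}/\chi.$$
Now use (3.2).

(iii) We have $0\le G'\le T_3\le\epsilon$. Each $\langle\sigma_x\sigma_y\rangle$ increases with $\beta$. So the increment of the bond energy is at most $\epsilon\|J\|_\infty$ times that of $p$.

(iv) We adapt the argument of Aizenman, Duminil-Copin and Sidoravicius [ADS] to random couplings. Let $0<\beta\le\beta_c$.

Call a bond percolation measure $Q$ *insertion tolerant* if each bond is open with conditional probability at least some $c>0$, given all other bonds. If $Q$ is also translation invariant, it has a.s. at most one infinite cluster [BuK], [GKN]. The Cauchy–Schwarz inequality then gives, for every box $\Lambda$,
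$$Q(0\leftrightarrow\infty)^2\le|\Lambda|^{-2}\sum_{x,y\in\Lambda}Q(x\leftrightarrow y).$$
By Proposition 3 we conclude:

$(*)$ *If $Q$ is translation invariant and insertion tolerant, and $Q(x\leftrightarrow y)\le G(x-y)$ for all $x,y$, then $Q(0\leftrightarrow\infty)=0$.*

A current assigns an integer $\mathbf n_e\ge0$ to each bond and has weight $\prod_e(\beta J_e)^{\mathbf n_e}/\mathbf n_e!$. Its sources are the sites of odd degree. For a box $\Lambda$, let $P^J_\Lambda$ be the law of two independent currents without sources in $\Lambda$. The current $\mathbf n^1$ lives on the bonds inside $\Lambda$, and $\mathbf n^2$ on the bonds meeting $\Lambda$. They correspond to free and to plus boundary conditions. Call $e$ open if $\mathbf n^1_e+\mathbf n^2_e>0$.

The switching lemma [ADS] gives
$$P^J_\Lambda(x\leftrightarrow y\text{ inside }\Lambda)=\langle\sigma_x\sigma_y\rangle_\Lambda\,\langle\sigma_x\sigma_y\rangle^+_\Lambda. \tag{3.9}$$
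For $e=\{u,v\}$ inside $\Lambda$, it also identifies $\langle\sigma_e\rangle^+_\Lambda-\langle\sigma_e\rangle_\Lambda$ as the normalized weight of the following pairs: $\mathbf n^1$ has no sources, $\mathbf n^2$ has sources $u,v$, and $u,v$ are not connected inside $\Lambda$.

In such a pair $u$ is connected to $\Lambda^c$, and $\mathbf n^2_e=0$. Raising $\mathbf n^2_e$ to $1$ is injective, removes the sources and multiplies the weight by $\beta J_e$. With monotonicity in $\Lambda$ we get
$$\beta J_e\big(\langle\sigma_e\rangle^+-\langle\sigma_e\rangle\big)\le P^J_\Lambda(u\leftrightarrow\Lambda^c). \tag{3.10}$$

Take the law of the open bonds under $\mathbb EP^J_\Lambda$, seen from a uniformly chosen site of $\Lambda$. Let $Q$ be a limit point as $\Lambda\uparrow\mathbb Z^d$. It is translation invariant, and $Q(x\leftrightarrow y)\le G(x-y)$ by (3.9).

To check insertion tolerance, condition on all couplings and currents off $e$. This fixes the parities of $\mathbf n^1_e$ and $\mathbf n^2_e$. If one of them is odd, then $e$ is open. Suppose both are even. Then "open" has weight $\sinh^2(\beta J_e)$ and "closed" has weight $1$. The product of the two partition functions, divided by its value at $J_e=0$, lies between $\cosh^2(\beta J_e)$ and $4\cosh^2(\beta J_e)$. So the odds for "open" are at least $\mathbb Et_e^2/4$. This bound passes to the limit $Q$.

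Average (3.10) over $J$ and over the position of $e$. By $(*)$, we obtain $J_e(\langle\sigma_e\rangle^+-\langle\sigma_e\rangle)=0$ a.s. for every bond. Thus the free and wired random-cluster measures $\phi^0_J,\phi^1_J$ have the same one-bond marginals. They are stochastically ordered, so they coincide [G].

The measure $\mathbb E\phi^0_J$ is translation invariant, with connectivity function $G$. It is also insertion tolerant. Indeed, in the expansion used in Lemma 1(c), "open" has weight at least $t_e$ and "closed" at most $1$, while $Z(t)$ varies by a factor at most $2$ as a function of $t_e$. So $(*)$ applies again, and
$$\mathbb E\langle\sigma_0\rangle^+=\mathbb E\phi^1_J(0\leftrightarrow\infty)=\mathbb E\phi^0_J(0\leftrightarrow\infty)=0.$$
Hence the plus and minus states coincide a.s., and the Gibbs measure is unique. $\diamondsuit$

### III.3: Block spins at the critical point

**Theorem 2:** *Under the assumptions of Theorem 1, let $\beta=\beta_c$. Let $f\ge0$ be a continuous function on $\mathbb R^d$ with compact support, not identically zero. Put*
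$$X_L=\sum_xf(x/L)\,\sigma_x,\qquad \Sigma_L^2=\mathbb E\langle X_L^2\rangle.$$
*There are constants $c,C>0$, depending on the model and on $f$, such that for all large $L$ and all real $z$ we have $\Sigma_L^2\ge cL^{d+1.95}$ and*
$$\mathbb E\,\Big|\log\big\langle e^{zX_L/\Sigma_L}\big\rangle-\frac{z^2}2\Big|\le C\,(z^2+z^4)\,L^{-0.3}. \tag{3.11}$$
*In particular, the law of $X_L/\Sigma_L$ at fixed $J$ converges to the standard Gaussian in $\mathbb P$-probability.*

**Proof:** Choose $\beta<\beta_c$ with $\chi=L^{1.95}$. There $\xi=o(L)$, by Theorem 1(ii). By Chebyshev's inequality, at least half of $\chi$ comes from sites with $|x|\le2\xi$. Since $G$ increases with $\beta$ and $f$ is bounded below on some ball, the bound on $\Sigma_L^2$ follows.

Put $K_L=3\langle X_L^2\rangle^2-\langle X_L^4\rangle$. The upper bound in (2.5) gives $K_L\ge0$. Combined with (2.7), it also gives $\mathbb E\langle X_L^4\rangle\le3\Sigma_L^4$. Therefore
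$$3\,\mathrm{Var}\big(\langle X_L^2\rangle\big)\le\mathbb EK_L. \tag{3.12}$$

Let $B$ be a cube of side $CL$ containing the support of $f(\cdot/L)$, and put $F=G*1_B$. The lower bound in (2.5) and Lemma 2(b) give
$$\mathbb EK_L\le C\sum_{w,w'}F(w)^2\,G(w-w')\,F(w')^2. \tag{3.13}$$
Both estimates are obtained in finite volume and pass to the limit.

We bound the sum in (3.13) uniformly for $\beta<\beta_c$, which suffices by left-continuity. With $r$ from Proposition 3, put
$$\frac1{q_1}=\frac12+\frac1{2r},\qquad\frac1{q_2}=\frac34-\frac5{4r}.$$
By the Hölder and Hausdorff–Young inequalities, the sum is at most
$$\|\hat G\|_r\,\|F^2\|_{q_1}^2=\|\hat G\|_r\,\|F\|_{2q_1}^4\le\|\hat G\|_r^5\,\|\hat1_B\|_{q_2}^4.$$
The function $\hat1_B$ is a product of Dirichlet kernels and $1<q_2<\infty$. So $\|\hat1_B\|_{q_2}\le CL^{d(1-1/q_2)}$, and the sum is at most $CL^{d+5d/r}$.

For $7\le d\le11$ we have $5d/r\le10.3$, and for $d>11$ we have $5d/r<d$. In all cases $5d/r\le d+3.3$. Hence
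$$\mathbb EK_L\le CL^{2d+3.3}\le CL^{-0.6}\,\Sigma_L^4. \tag{3.14}$$

Finally we use a consequence of the Lee–Yang theorem, due to Newman [N]. For a non-negative combination of spins in a zero-field ferromagnet, and real $z$,
$$\frac{z^2}2\langle X_L^2\rangle-\frac{z^4}{24}K_L\le\log\langle e^{zX_L}\rangle\le\frac{z^2}2\langle X_L^2\rangle.$$
Replace $z$ by $z/\Sigma_L$ and use (3.12) and (3.14). This gives (3.11). $\diamondsuit$

### Heuristic considerations: the role of six dimensions

Proposition 2 is uniform in $\nu$. Take $J_e\in\{0,1\}$, with a density of open bonds below the percolation threshold, and let $\beta\to\infty$. Then $G$ becomes the connectivity function of Bernoulli percolation, and we recover the triangle condition of [HS]. That condition is expected to fail for $d\le6$. So $d>6$ should be optimal for triangle bounds that hold for all distributions at once.

For a fixed distribution with $\beta_c<\infty$, one expects mean-field behavior in dimensions $5$ and $6$ as well, with the bubble diagram in place of the triangle. A proof would presumably need good estimates on $\mathbb E[\langle\sigma_0\sigma_x\rangle^2]$, which the method above avoids. We leave this open.

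## References

[A] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, Comm. Math. Phys. **86**, 1–48 (1982)

[ABF] M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp, J. Stat. Phys. **47**, 343–374 (1987)

[ACCN] M. Aizenman, J. Chayes, L. Chayes, C. Newman, The phase boundary in dilute and random Ising and Potts ferromagnets, J. Phys. A **20**, L313–L318 (1987)

[ADS] M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, Comm. Math. Phys. **334**, 719–742 (2015)

[AF] M. Aizenman, R. Fernández, On the critical behavior of the magnetization in high-dimensional Ising models, J. Stat. Phys. **44**, 393–454 (1986)

[AN] M. Aizenman, C. Newman, Tree graph inequalities and critical behavior in percolation models, J. Stat. Phys. **36**, 107–143 (1984)

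[BuK] R. Burton, M. Keane, Density and uniqueness in percolation, Comm. Math. Phys. **121**, 501–505 (1989)

[CCFS] J. Chayes, L. Chayes, D. Fisher, T. Spencer, Correlation length bounds for disordered Ising ferromagnets, Comm. Math. Phys. **120**, 501–523 (1989)

[DMPS] H. Duminil-Copin, A. Markar, R. Panis, G. Slade, A random walk approach to high-dimensional critical phenomena, preprint

[DP] H. Duminil-Copin, R. Panis, An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$, preprint (2024)

[EKM] A. van Enter, C. Külske, C. Maes, Comment on "Critical behavior of the randomly spin diluted 2D Ising model: a grand ensemble approach", Phys. Rev. Lett. **84**, 6134 (2000)

[EMSS] A. van Enter, C. Maes, R. Schonmann, S. Shlosman, The Griffiths singularity random field, in: On Dobrushin's Way, Amer. Math. Soc. (2000)

[F] J. Fröhlich, On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions, Nucl. Phys. B **200**, 281–296 (1982)

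[G] G. Grimmett, The Random-Cluster Model, Springer (2006)

[GKN] A. Gandolfi, M. Keane, C. Newman, Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses, Probab. Theory Relat. Fields **92**, 511–527 (1992)

[Gri] R. Griffiths, Nonanalytic behavior above the critical point in a random Ising ferromagnet, Phys. Rev. Lett. **23**, 17–19 (1969)

[H] A. B. Harris, Effect of random defects on the critical behaviour of Ising models, J. Phys. C **7**, 1671–1692 (1974)

[Ha] T. E. Harris, A lower bound for the critical probability in a certain percolation process, Proc. Cambridge Philos. Soc. **56**, 13–20 (1960)

[HS] T. Hara, G. Slade, Mean-field critical behaviour for percolation in high dimensions, Comm. Math. Phys. **128**, 333–391 (1990)

[K] C. Külske, (Non-) Gibbsianness and phase transitions in random lattice spin models, Markov Process. Related Fields **5**, 357–383 (1999), arXiv:math-ph/9904024

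[N] C. Newman, Inequalities for Ising models and field theories which obey the Lee–Yang theorem, Comm. Math. Phys. **41**, 1–9 (1975)

[O] OpenAI, Quenched SLE$_3$ universality for the weak random-bond Ising model, preprint, github.com/openai/math (2026)

[S] A. Sakai, Lace expansion for the Ising model, Comm. Math. Phys. **272**, 283–344 (2007); Correct bounds on the Ising lace-expansion coefficients, Comm. Math. Phys. **392**, 783–823 (2022)

[Si] B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, Comm. Math. Phys. **77**, 111–126 (1980)
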